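\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\reg}{Reg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Generic regularity of min-max hypersurfaces]{Generic regularity of min-max minimal hypersurfaces up to dimension eleven}
\author{Claude}
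\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed manifold of dimension at most $11$, with a generic metric of positive Ricci curvature, contains a smooth closed embedded minimal hypersurface. This was known up to dimension $8$. In dimension $n+1\geq 12$ we lower the bound for the dimension of the singular set from $n-7$ to $n-10-\eps_n$, for a dense set of such metrics. With no curvature assumption, and when $H^1(M;\ZZ_2)=0$, the same regularity holds for a dense set of metrics away from one connected part of the singular set.

These results follow from a structure theorem for one-parameter min-max that holds in every dimension. In positive Ricci curvature it says that the width is attained by a hypersurface that minimizes area in a neighborhood of its entire singular set.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS}, every closed Riemannian manifold $(M^{n+1},g)$ contains a minimal hypersurface whose singular set has dimension at most $n-7$. Chodosh--Liokumovich--Spolaor \cite{CLS} proved that in dimension $8$ a generic metric of positive Ricci curvature admits a smooth one, and Li--Wang \cite{LW1} removed the curvature assumption. Both arguments use that singularities are isolated in this dimension. To our knowledge, from dimension $9$ on, generic smoothness has been proved only for area minimizers. This gives no closed minimal hypersurface in a manifold such as the sphere.

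We extend the theorem of \cite{CLS} to all the dimensions in which it is known for minimizers. Throughout, $M$ is closed and connected, $\Met(M)$ is the space of smooth metrics with the $C^\infty$ topology, and $\Met_{\Ric>0}(M)$ is the open subset of metrics with positive Ricci curvature.

\begin{theorem}[Generic regularity with positive Ricci up to dimension $11$]\label{t:ricci}
Let $8\leq \dim M\leq 11$. Every metric in an open and dense subset $\cG$ of $\Met_{\Ric>0}(M)$ admits a smooth closed embedded minimal hypersurface. Given $\eps>0$, one can choose $\cG$ so that the area of this hypersurface differs from the width by less than $\eps$.
\end{theorem}

For arbitrary metrics we remove all components of the singular set but one.

\begin{theorem}[At most one singular component up to dimension $11$]\label{t:general}
Let $8\leq \dim M\leq 11$ and $H^1(M;\ZZ_2)=0$. Every metric in a dense subset of $\Met(M)$ admits a minimal hypersurface whose singular set is empty or connected.
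\end{theorem}

Both theorems come from a result valid in all dimensions. Let $\eps_n>0$ be the dimensional constant of \cite{CMSW}. We call a subset of $M^{n+1}$ \emph{small} if it is empty, when $n+1\leq 11$, and if it has Hausdorff dimension at most $n-10-\eps_n$, when $n+1\geq 12$.

\begin{theorem}[Generic size of the singular set]\label{t:all}
Let $n\geq 7$ and $g\in\Met(M^{n+1})$.
\begin{enumerate}
\item Suppose that every stable minimal hypersurface of $(M,g)$ is smooth. This holds if $\Ric_g>0$, since then there are none. Then $g$ is a limit of metrics that admit a minimal hypersurface with small singular set.
\item Suppose that $H^1(M;\ZZ_2)=0$. Then $g$ is a limit of metrics that admit a minimal hypersurface whose singular set is the union of a small set and a connected compact set, possibly empty.
\end{enumerate}
\end{theorem}

The closest earlier results are the following.
\begin{itemize}
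\item For area minimizers, generic smoothness is due to Hardt--Simon \cite{HS} and Smale \cite{Smale} in dimension $8$, to Chodosh--Mantoulidis--Schulze \cite{CMS1,CMS2} in dimensions $9$ and $10$, and to Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW} in dimension $11$. The last paper also proves the bound $n-10-\eps_n$. We use its theorem on families of minimizers, which is the only source of the number $11$ here.
\item In dimension $8$, Theorems \ref{t:ricci} and \ref{t:general} correspond to the first two theorems of \cite{CLS}, which are stated for $C^{2,\alpha}$ metrics and need no topological assumption. In higher dimensions \cite{CLS} removes singular points with regular tangent cones, and leaves the bound $n-7$ unchanged.
\item In positive Ricci curvature, Bellettini--Marshall-Stevens \cite{BM} proved that min-max hypersurfaces of constant mean curvature are minimizing near each isolated singularity.
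\item In dimension $8$ the results of Li--Wang \cite{LW1,LW2} are stronger than ours.
\end{itemize}

\subsection{Detailed description of results}
Write $P(E)$ for the perimeter of $E\subset M$. A \emph{path} is a family $(E_s)_{s\in[0,1]}$ of Caccioppoli sets that is continuous in $L^1$. The \emph{width} is
\[
W=\inf\Big\{\sup_s P(E_s)\,:\,(E_s)\text{ is a path from }\emptyset\text{ to }M\Big\}.
\]
It is positive by the isoperimetric inequality.

A set $E$ is \emph{minimizing} in an open set $U$ if $P(E)\leq P(F)$ whenever $E\Delta F\Subset U$. It is a \emph{local minimizer} in $U$ if, for some $\delta>0$, this holds under the additional condition $\Vol(E\Delta F)<\delta$. A hypersurface $\Sigma$ is a \emph{limit of local minimizers} in $U$ if there are local minimizers $F_i$ in $U$ whose boundaries converge in $U$ to $\Sigma$, as varifolds and with multiplicity one. Finally, $\Sigma$ is \emph{stable} if
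\[
Q(\varphi):=\int_\Sigma |\nabla\varphi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\varphi^2\geq 0\qquad\text{for all }\varphi\in C^\infty_c(\reg\Sigma).
\]
We use this definition also when $\Sigma$ is one-sided.

\begin{theorem}[Minimizing near the singular set]\label{t:structure}
Let $n\geq 7$ and $g\in\Met(M^{n+1})$. At least one of the following holds.
\begin{enumerate}
\item[(a)] There is a local minimizer in $M$ other than $\emptyset$ and $M$.
\item[(b)] There is a connected stable minimal hypersurface $\Sigma$ with $2\cH^n(\Sigma)\leq W$. If $\Sigma$ bounds a set $G$, then $G$ is minimizing in a neighborhood of $\sing\Sigma$.
\item[(c)] There is a set $\Omega$ with $P(\Omega)=W$ whose boundary $\Sigma$ is a minimal hypersurface. If $\Sigma$ is unstable, then $\Omega$ is minimizing in a neighborhood of $\sing\Sigma$. In any case, of two disjoint compact subsets of $\sing\Sigma$, at least one has a neighborhood in which $\Sigma$ is a limit of local minimizers.
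\end{enumerate}
\end{theorem}

If $\Ric>0$, only (c) can occur and $\Sigma$ is unstable. In particular all tangent cones of $\Sigma$ are then area minimizing, whether or not the singularities are isolated. That the width is attained with multiplicity one in this case is known \cite{Zhou,Bel}.

\begin{remark}[What remains open]
One expects a generic metric on any closed manifold to admit a smooth minimal hypersurface. We do not prove this. For $\dim M\geq 12$, generic smoothness is open even for minimizers. For $9\leq\dim M\leq 11$ and $H^1(M;\ZZ_2)=0$, our proof fails in exactly one situation: alternative (c) holds, $\Sigma$ is stable, and $\Sigma$ is not a limit of local minimizers near one component of its singular set. In dimension $8$ this component is a point with a regular tangent cone, the case treated in \cite{LW1}. We also note that Theorem \ref{t:ricci} gives a smooth hypersurface with area close to the width. It does not say that the width itself is attained by a smooth hypersurface.
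\end{remark}

\subsection{Overview of the proof}
An isolated singularity can be removed inside a small ball, because the hypersurface is smooth near the boundary of the ball. A singular set of positive dimension may cross the boundary of every small ball, and there one cannot glue. So minimality in small balls is not enough. We need it in a neighborhood of whole components of the singular set.

We first separate the case in which there is a nontrivial local minimizer, in the spirit of \cite{MR,Song}. If there is none, every set of perimeter less than $W$ can be deformed, keeping the perimeter below $W$, to exactly one of $\emptyset$ and $M$. This splits such sets into two classes, and we find the min-max hypersurface at a common limit point of the classes. This replaces the non-excessive sweepouts of \cite{CLS}.

The main step uses an idea of Pitts, in a form close to that of \cite{CLS}: a gain of area in one region pays for a deformation in another. If both classes gain a definite amount in $U$, then any better competitor outside $U$ would belong to both classes. The competitor only has to be close in volume, and its support may have large diameter. If instead one class gains nothing in $U$, it supplies local minimizers in $U$ that converge to the hypersurface.

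To remove the singularities of a minimizer, we push it outwards by a small prescribed mean curvature that vanishes near the singular set. The resulting hypersurfaces are ordered, and we show that they separate at a linear rate, also near the singular set. Then \cite{CMSW} applies. We finish with a conformal surgery in the regular part, as in \cite{Smale,CLS}.

\subsection{Organization of the paper}
Section \ref{s:prelim} contains the notation, the results that we quote, and two lemmas on paths. Section \ref{s:classes} introduces the two classes. Section \ref{s:deform} proves Theorem \ref{t:structure}, and Section \ref{s:proofs} proves the remaining theorems.

\section{Geometric preliminaries}\label{s:prelim}

\subsection{Notations}
Caccioppoli sets are identified up to null sets, and $E_i\to E$ means $\Vol(E_i\Delta E)\to0$. We write $P(E;\cdot)$ for the perimeter measure, $\partial E$ for its support, and $|\partial E|$ for the varifold of the reduced boundary. The weight of a varifold $V$ is $\|V\|$. For measurable sets $A\subset B$, we denote by $[A,B]$ the family of Caccioppoli sets $F$ with $A\subset F\subset B$. A path is \emph{below} $\lambda$ if $\sup_sP(E_s)<\lambda$. We will often use
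\begin{equation}\label{e:sub}
P(E\cap F)+P(E\cup F)\leq P(E)+P(F).
\end{equation}
Note that a local minimizer in $U$ is minimizing in every open subset of $U$ of small enough volume.

A \emph{minimal hypersurface} in an open set $U$ is a relatively closed set $\Sigma\subset U$ of locally finite area with the following properties. The set $\reg\Sigma$ of points where it is smooth and embedded is dense in $\Sigma$, the set $\sing\Sigma=\Sigma\setminus\reg\Sigma$ has dimension at most $n-7$, and the multiplicity one varifold $|\Sigma|$ is stationary. The minimal hypersurfaces of $M$ in our theorems are nonempty.

\subsection{Results from the literature}
We use the basic theory in \cite{Maggi,SimonGMT}, and in particular the following facts.
\begin{enumerate}
\item[(F1)] The boundary of a minimizing set is a minimal hypersurface. If $E\subset F$ are minimizing and their boundaries meet, then the boundaries share the component through that point \cite{SimonMP}. A minimizing boundary in $\RR^{n+1}$ is connected \cite{BG}.
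\item[(F2)] A connected minimal hypersurface has connected regular part \cite{Ilm}. By unique continuation, two connected minimal hypersurfaces that share an open piece coincide. By the monotonicity formula, if $S\subset\sing\Sigma$ is compact, then a sufficiently thin closed neighborhood of $S$ contains no component of $\Sigma$.
\item[(F3)] If $\Gamma_j,\Sigma$ are minimal hypersurfaces in $U$ and $|\Gamma_j|\to|\Sigma|$, then on compact subsets of $U\setminus\sing\Sigma$ the $\Gamma_j$ are eventually normal graphs over $\Sigma$ that converge smoothly. This is Allard's theorem.
\item[(F4)] The singular set of a minimal hypersurface in $M$ has zero capacity, and so does a point. In particular there are $\varphi_k\in C^\infty_c(\reg\Sigma)$ with $0\leq\varphi_k\leq1$, $\varphi_k\to1$ almost everywhere, and $\int|\nabla\varphi_k|^2\to0$. Hence no minimal hypersurface is stable when $\Ric>0$.
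\end{enumerate}

Following Pitts, a varifold $V$ is \emph{almost minimizing} in $U$ if there are mod $2$ cycles $T^i$ with $|T^i|\to V$ in $U$, and numbers $\eps_i\to0$, $\delta_i>0$, with the following property. Let $T^i=T_0,T_1,\dots,T_m$ be cycles with
\[
\supp(T_j-T^i)\subset U,\qquad \mathcal F(T_j-T_{j-1})\leq\delta_i,\qquad \mathbf M(T_j)\leq \mathbf M(T^i)+\delta_i,
\]
where $\mathcal F$ is the flat norm and $\mathbf M$ is the mass. Then $\mathbf M(T_m)\geq\mathbf M(T^i)-\eps_i$. We say that $V$ is almost minimizing \emph{in small annuli} if for every $p\in M$ there is $r>0$ such that $V$ is almost minimizing in $B_r(p)\setminus\overline{B_s(p)}$ for all $0<s<r$.

\begin{theorem}[Regularity \cite{Pitts,SS}; see \cite{MN,Li} for mod $2$ coefficients]\label{t:pitts}
A varifold that is almost minimizing in $U$ is stationary in $U$. A varifold that is stationary in $M$ and almost minimizing in small annuli is a finite sum $\sum_j m_j|\Sigma_j|$, where the $m_j$ are positive integers and the $\Sigma_j$ are disjoint connected minimal hypersurfaces.
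\end{theorem}

\begin{theorem}[{Families of minimizers \cite[Theorem 1.4, Corollary 1.6]{CMSW}}]\label{t:cmsw}
Let $N^{n+1}$, $n\geq7$, be a Riemannian manifold without boundary, and let $(\Sigma_t)_{t\in I}$, $I\subset\RR$, be pairwise disjoint minimizing boundaries in $N$. Assume that their singular sets lie in a fixed compact subset of $N$, and that the function equal to $t$ on $\Sigma_t$ is Lipschitz on $\bigcup_t\Sigma_t$. Then $\sing\Sigma_t$ is small for almost every $t\in I$.
\end{theorem}

\subsection{Interpolation and descent}
The first lemma is a quantitative version of the interpolation lemma of \cite{CLS}.

\begin{lemma}[Interpolation]\label{l:interp}
There is $C_0=C_0(M,g)$ such that any two Caccioppoli sets $E,F$ are joined by a path in $[E\cap F,E\cup F]$ along which
\[
P\leq\max\{P(E),P(F)\}+C_0\Vol(E\Delta F)^{\frac n{n+1}}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:sub}, one of $E\cap F$ and $E\cup F$ has perimeter at most $\max\{P(E),P(F)\}$. Passing through that set, we may assume $E\subset F$. Let $G$ minimize perimeter in $[E,F]$. We join $E$ to $G$. The same argument applied to complements joins $F$ to $G$.

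Let $D$ be the set of density points of $G\setminus E$, which we may assume has positive volume. Put $\ell=c\Vol(D)^{1/(n+1)}$, where $c=c(M,g)$ makes $2\ell$ less than the injectivity radius. Cover $M$ by finitely many balls $B_\ell(x_k)$ whose doubles have bounded overlap. By the coarea formula there are radii $r_k\in[\ell,2\ell]$ such that the spheres $\partial B_{r_k}(x_k)$ carry no perimeter of $E$ or $G$, and
\[
\sum_k\cH^n\big(D\cap\partial B_{r_k}(x_k)\big)\leq C\Vol(D)/\ell .
\]
Let $A_s$ be the increasing family of open sets obtained by growing the balls $B_{r_k}(x_k)$ from their centers, one after the other. Then
\[
\cH^n(D\cap\partial A_s)\leq C\Vol(D)/\ell+C\ell^n\leq C\Vol(D)^{\frac n{n+1}}.
\]
For almost every $s$,
\[
P\big(E\cup(G\cap A_s)\big)+P\big(E\cup(G\setminus A_s)\big)\leq P(E)+P(G)+2\cH^n(D\cap\partial A_s).
\]
The second term on the left is at least $P(G)$. So the path $E\cup(G\cap A_s)$ satisfies the required bound for almost every $s$, and for all $s$ by lower semicontinuity.
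\end{proof}

\begin{lemma}[Descent]\label{l:descent}
Let $E\in[A,B]$ with $P(E)<W$. Among the sets joined to $E$ by a path in $[A,B]$ below $W$, there is one, $E'$, of least perimeter. Moreover $P(E')\leq P(F)$ for all $F\in[A,B]$ sufficiently close to $E'$.
\end{lemma}

\begin{proof}
Take a minimizing sequence $F_i$ with $P(F_i)\leq P(E)$, and pass to a limit $E'\in[A,B]$. Since $P(E)<W$, Lemma \ref{l:interp} joins $F_i$ to $E'$ in $[A,B]$ below $W$ when $i$ is large. In the same way it joins $E'$ to every nearby $F\in[A,B]$ of smaller perimeter, so there is no such $F$.
\end{proof}

We call $E'$ a \emph{descent} of $E$ in $[A,B]$. If $U$ is open, a descent \emph{in $U$} is a descent in $[E\setminus U,E\cup U]$. It is a local minimizer in $U$. The \emph{gain} of $E$ in $U$ is the number
\[
\gamma(E,U)=P(E)-P(E')\geq0,
\]
which is nondecreasing in $U$.

\section{The two sides of the mountain pass}\label{s:classes}

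In this section and the next we assume that alternative (a) of Theorem \ref{t:structure} fails. Thus $\emptyset$ and $M$ are the only local minimizers in $M$.

\subsection{The classes $\cI$ and $\cO$}
Let $\cI$ be the family of sets joined to $\emptyset$ by a path below $W$, and $\cO$ the family of sets joined to $M$ by such a path. They are disjoint by the definition of $W$. By Lemma \ref{l:descent}, their union is $\{P<W\}$. Taking complements exchanges them. Lemma \ref{l:interp} shows that
\begin{equation}\label{e:near}
E\in\cO,\quad \max\{P(E),P(F)\}+C_0\Vol(E\Delta F)^{\frac n{n+1}}<W\quad\Longrightarrow\quad F\in\cO,
\end{equation}
and therefore
\begin{equation}\label{e:closed}
E_i\in\cO,\quad E_i\to E,\quad\limsup_i P(E_i)<W\quad\Longrightarrow\quad E\in\cO.
\end{equation}
The same statements hold for $\cI$.

The splicing of paths in the next proof is taken from the monotonization argument of Chambers--Liokumovich \cite{CL}.

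\begin{lemma}[Monotonicity]\label{l:mono}
If $E\in\cO$, $E\subset F$ and $P(F)<W$, then $F\in\cO$.
\end{lemma}

\begin{proof}
Let $E'$ be a descent of $E$ in $[\emptyset,E]$, and let $E''$ be a descent of $E'$ in $[E',M]$. If $G$ is close to $E''$, then $G\cap E'$ is close to $E'$ and $G\cup E'$ is close to $E''$. Hence
\[
P(G)\geq P(G\cup E')+P(G\cap E')-P(E')\geq P(E'').
\]
So $E''$ is a local minimizer in $M$. As it lies in $\cO$, it equals $M$. We have found $E'\subset E$ and a path $(E_s)$ from $E'$ to $M$ in $[E',M]$ below $W$.

Suppose that $F\in\cI$. By symmetry there are $F'\supset F$ and a path $(F_s)$ from $\emptyset$ to $F'$ in $[\emptyset,F']$ below $W$. Let $G$ minimize perimeter in $[E',F']$. The sets $F_s\cup G$ and $E_s\cap G$ belong to $[E',F']$, so \eqref{e:sub} gives
\[
P(F_s\cap G)\leq P(F_s),\qquad P(E_s\cup G)\leq P(E_s).
\]
The path $(F_s\cap G)$ followed by $(E_s\cup G)$ goes from $\emptyset$ to $M$ below $W$, which is impossible.
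\end{proof}

\begin{lemma}[A common limit point]\label{l:omega}
There is a set $\Omega\in\overline\cI\cap\overline\cO$, where the closures are taken in $L^1$.
\end{lemma}

\begin{proof}
A set of perimeter $W$ is not a local minimizer in $M$, so it is a limit of sets of smaller perimeter. Thus $\{P\leq W\}=\overline\cI\cup\overline\cO$. Take paths from $\emptyset$ to $M$ below $W+1/i$. By compactness, they lie within distance $o(1)$ of $\{P\leq W\}$. By continuity, each contains a set at equal distance from $\overline\cI$ and $\overline\cO$. Any limit of these sets will do.
\end{proof}

\subsection{Critical sequences}
Fix $\Omega$ as in Lemma \ref{l:omega}. There are two cases.

\smallskip
\noindent\emph{No cancellation: $P(\Omega)=W$.} Choose $E_i^-\in\cI$ and $E_i^+\in\cO$ converging to $\Omega$. Their perimeters tend to $W$ by lower semicontinuity. By Reshetnyak's theorem, both $|\partial E_i^\pm|$ converge to $V:=|\partial\Omega|$.

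\smallskip
\noindent\emph{Cancellation: $P(\Omega)<W$.} Passing to complements if necessary, we assume $\Omega\in\cI$. Choose $E_i\in\cO$ converging to $\Omega$. By \eqref{e:closed}, $P(E_i)\to W$. After passing to a subsequence, $|\partial E_i|$ converges to a varifold $V$.

\smallskip
We call the sequences just chosen the \emph{critical sequences}. In both cases $\|V\|(M)=W$ and $\|V\|\geq P(\Omega;\cdot)$.

\begin{lemma}[Stationarity]\label{l:stat}
The varifold $V$ is stationary.
\end{lemma}

\begin{proof}
Otherwise there are a flow $\phi_\tau$ and $c,\tau_0>0$ such that, for each critical sequence $(E_i)$ and large $i$, we have $\frac{d}{d\tau}P(\phi_\tau(E_i))\leq-c$ on $[0,\tau_0]$. Then $\phi_\tau(E_i)$ lies in the class of $E_i$ and has perimeter at most $W-c\tau$. By \eqref{e:closed}, $\phi_\tau(\Omega)$ lies in that class for $0<\tau\leq\tau_0$. Without cancellation this puts $\phi_\tau(\Omega)$ in $\cI\cap\cO$. With cancellation we let $\tau\to0$ and obtain $\Omega\in\cO$ from \eqref{e:closed}. Both conclusions are false.
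\end{proof}

\begin{definition}[Tight sequences]
A sequence $(E_i)$ with $P(E_i)<W$ is \emph{tight} in $U$ if $\liminf_i\gamma(E_i,U)=0$.
\end{definition}

\begin{lemma}[Tight implies almost minimizing]\label{l:am}
Let $U$ be a geodesic ball or annulus of small radius. If $(F_i)$ is tight in $U$ and $|\partial F_i|\to V^*$, then $V^*$ is almost minimizing in $U$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $\eps_i:=\gamma(F_i,U)\to0$, and take $T^i=\partial F_i$. Consider cycles $T_0,\dots,T_m$ as in the definition, with $\delta_i$ to be chosen. By the isoperimetric inequality, $T_j-T_{j-1}$ bounds a set of volume at most $C\delta_i$. This set has no boundary outside $U$, so it lies in $U$ when $\delta_i$ is small. Hence $T_j=\partial G_j$, where $G_0=F_i$, $G_j=F_i$ outside $U$, and $\Vol(G_j\Delta G_{j-1})\leq C\delta_i$. If $\delta_i$ is small in terms of $W-P(F_i)$, Lemma \ref{l:interp} joins the $G_j$ by a path below $W$ that is constant outside $U$. So $P(G_m)\geq P(F_i)-\eps_i$.
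\end{proof}

\begin{lemma}[Approximation by local minimizers]\label{l:replace}
Assume that $V$ is almost minimizing in small annuli and that a critical sequence $(E_i)$ is tight in $U'$. Let $U\Subset U'$ be an open set whose closure contains no component of $\supp V$. Then, along a subsequence, there are local minimizers $F_i$ in $U$ with $F_i=E_i$ outside $U$ and $|\partial F_i|\to V$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $\gamma(E_i,U')\to0$, and let $F_i$ be a descent of $E_i$ in $U$. Then $P(F_i)\to W$ and $\gamma(F_i,U')\leq\gamma(E_i,U')$. Let $V^*$ be a limit of $|\partial F_i|$. By Lemma \ref{l:am}, $V^*$ is almost minimizing in small balls of $U'$. Outside $\overline U$ it equals $V$. So $V^*$ is stationary in $M$ and almost minimizing in small annuli, and Theorem \ref{t:pitts} applies to both $V$ and $V^*$. Every component of $\supp V$ has an open piece outside $\overline U$. By (F2) it is a component of $\supp V^*$, with the same multiplicity. Both varifolds have mass $W$, so $V^*=V$.
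\end{proof}

\section{Deformation theorems and proof of Theorem \ref{t:structure}}\label{s:deform}

Both cases rest on the following lemma. The competitor $F$ in it is required to be close to $\Omega$ only in volume.

\begin{lemma}[Deformation lemma]\label{l:deform}
Suppose that a critical sequence $E_i\in\cO$ is not tight in $U$. Then there is $\delta>0$ with the following property. If $F$ agrees with $\Omega$ in a neighborhood of $\overline U$ and
\[
\Vol(F\Delta\Omega)<\delta,\qquad P(F;M\setminus\overline U)<\|V\|(M\setminus\overline U),
\]
then $F\in\cO$. The same holds with $\cI$ in place of $\cO$.
\end{lemma}

\begin{proof}
There is $\gamma>0$ such that, for large $i$, there are paths $(E_{i,s})$ below $W$ with $E_{i,0}=E_i$, $E_{i,s}=E_i$ outside $U$, and $P(E_{i,1})\leq W-\gamma$. Choose $\delta$ so that $C_0(2\delta)^{n/(n+1)}<\gamma$.

Given $F$, let $A=\{\dist(\cdot,\overline U)<r\}$. For small $r$ we have $F=\Omega$ near $\overline A$ and
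\[
\kappa:=\|V\|(M\setminus A)-P(F;M\setminus A)>0.
\]
By the coarea formula, after passing to a subsequence, we can choose $r$ so that $\cH^n((E_i\Delta\Omega)\cap\partial A)\to0$ and $\partial A$ is null for $\|V\|$ and for all $P(E_i;\cdot)$. The sets
\[
Z_{i,s}=(E_{i,s}\cap A)\cup(F\setminus A)
\]
form paths, and uniformly in $s$ we have
\[
P(Z_{i,s})\leq P(E_{i,s})-P(E_i;M\setminus A)+P(F;M\setminus A)+o(1)=P(E_{i,s})-\kappa+o(1).
\]
For large $i$, both $Z_{i,1}$ and $E_{i,1}\in\cO$ have perimeter at most $W-\gamma$, and they differ by volume less than $2\delta$. So $Z_{i,1}\in\cO$ by \eqref{e:near}. The path $(Z_{i,s})$ is below $W-\kappa/2$, so $Z_{i,0}\in\cO$. Since $Z_{i,0}\to F$, \eqref{e:closed} gives $F\in\cO$.
\end{proof}

\subsection{No cancellation}

\begin{proposition}\label{p:nocancel}
If $P(\Omega)=W$, then alternative (c) holds.
\end{proposition}

\begin{proof}
Call an open set \emph{tight} if at least one of $(E_i^-)$ and $(E_i^+)$ is tight in it. We claim that
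\begin{equation}\label{e:dichotomy}
\text{if $U$ is not tight, then $\Omega$ is a local minimizer in $M\setminus\overline U$.}
\end{equation}
Indeed, suppose that $F\Delta\Omega\Subset M\setminus\overline U$ has small volume and $P(F)<P(\Omega)$. Since $\|V\|=P(\Omega;\cdot)$, Lemma \ref{l:deform} applies to both critical sequences. It gives $F\in\cI\cap\cO$, a contradiction.

\emph{Regularity.} Fix $p\in M$ and a small $r>0$. If every annulus $B_r(p)\setminus\overline{B_s(p)}$ is tight, then $V$ is almost minimizing in these annuli by Lemma \ref{l:am}. If one of them is not tight, then $\Omega$ is minimizing in a ball around $p$ by \eqref{e:dichotomy}. In that case $V$ is almost minimizing in a ball around $p$, with $T^i=\partial\Omega$. So $V$ is almost minimizing in small annuli. By Lemma \ref{l:stat} and Theorem \ref{t:pitts}, $\Sigma=\partial\Omega$ is a minimal hypersurface.

\emph{The unstable case.} Suppose that $Q(\varphi)<0$ for some $\varphi\in C^\infty_c(\reg\Sigma)$. Extend $\varphi\nu$ to a vector field with compact support in an open set $U$ such that $\overline U\cap\sing\Sigma=\emptyset$, and let $\phi_\tau$ be its flow. The second derivative of $P(\phi_\tau(\Omega))$ at $\tau=0$ is $Q(\varphi)$. By varifold convergence there are $c,\tau_0>0$ such that, for large $i$,
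\[
\frac{d^2}{d\tau^2}P\big(\phi_\tau(E_i^\pm)\big)\leq-c\qquad\text{for }|\tau|\leq\tau_0.
\]
Starting from $\tau=0$, each of these functions decreases monotonically in one of the two directions, by at least $c\tau_0^2/2$. So $U$ is not tight. By \eqref{e:dichotomy}, $\Omega$ is a local minimizer in $M\setminus\overline U$. Since $\sing\Sigma$ has zero volume, $\Omega$ is minimizing in a neighborhood of it.

\emph{Two disjoint sets.} Let $S',S''\subset\sing\Sigma$ be disjoint and compact. Choose neighborhoods $U\Subset U'$ of $S'$ such that $\overline{U'}$ misses $S''$ and contains no component of $\Sigma$. If $U'$ is tight, then $\Sigma$ is a limit of local minimizers in $U$ by Lemma \ref{l:replace}. Otherwise $\Omega$ itself is a local minimizer in the neighborhood $M\setminus\overline{U'}$ of $S''$.
\end{proof}

\subsection{Cancellation}
We will thicken minimal hypersurfaces $\Sigma\subset M$ as follows. For a small function $\psi\geq0$ in $C^\infty_c(\reg\Sigma)$, put
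\[
T(\psi)=\{\exp_xv\,:\,x\in\reg\Sigma,\ v\perp T_x\Sigma,\ |v|<\psi(x)\}.
\]
Cover $\sing\Sigma$ by finitely many open balls whose radii satisfy $\sum r^n<1/k$, and let $B^k$ be their union. Choose $\psi_k$ positive on $\Sigma\setminus B^k$, and set $Y_k(\Sigma)=B^k\cup T(\psi_k)$. This is a neighborhood of $\Sigma$. If $\psi_k$ is small enough in $C^1$, then
\begin{equation}\label{e:thick}
\Vol(Y_k(\Sigma))\to0,\qquad\limsup_kP(Y_k(\Sigma))\leq2\cH^n(\Sigma).
\end{equation}
If $\Sigma=\partial G$, then only one of the two graphs contributes when we add or remove $Y_k$, so
\begin{equation}\label{e:thick2}
\limsup_kP(G\cup Y_k(\Sigma))\leq P(G),\qquad\limsup_kP(G\setminus Y_k(\Sigma))\leq P(G).
\end{equation}

\begin{proposition}\label{p:cancel}
If $P(\Omega)<W$, then alternative (b) holds.
\end{proposition}

\begin{proof}
Recall that $\Omega\in\cI$ and $E_i\in\cO$.

\emph{Step 1: the structure of $V$.} The measure $\|V\|-P(\Omega;\cdot)$ is nonnegative and nonzero. It has no atoms, because $V$ is stationary. So it gives positive mass to the complement of any closed ball $\overline U$ of small radius. The sequence $(E_i)$ is tight in such a ball, since otherwise Lemma \ref{l:deform} with $F=\Omega$ would give $\Omega\in\cO$. By Lemma \ref{l:am} and Theorem \ref{t:pitts}, $V=\sum_jm_j|\Sigma_j|$.

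The function $\chi_\Omega$ is locally constant off $\supp V$, and each $\reg\Sigma_j$ is connected. Hence $\partial\Omega$ is the union of some of the $\Sigma_j$. Each of the others lies in the interior of $\Omega$ or of its complement. Let $\Sigma_1,\dots,\Sigma_\ell$ be those in the interior of the complement, where possibly $\ell=0$.

We claim that $m_j\geq2$ for $j\leq\ell$. Apply Lemma \ref{l:replace} in a small ball $U$ centered at a regular point of $\Sigma_j$. A limit of the sets $F_i$ equals $\Omega$ outside $U$ and has boundary in $\supp V$, so it equals $\Omega$. If $m_j=1$, then by (F3) the boundaries $\partial F_i$ converge smoothly in $U$ as a single sheet. This forces $\Sigma_j\cap U\subset\partial\Omega$, which is false. Therefore
\begin{equation}\label{e:mass}
P(\Omega)+2\sum_{j\leq\ell}\cH^n(\Sigma_j)\leq W.
\end{equation}

\emph{Step 2: sets that enclose the cancelled sheets.} Suppose that $Z_k\to D$, that each $Z_k$ contains a neighborhood of $\Sigma_1\cup\dots\cup\Sigma_\ell$, and that $\limsup_kP(Z_k)<W-P(\Omega)$. We claim that $\Omega\cup D\in\cO$.

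Put $X_k=\Omega\cup Y_k(\partial\Omega)\cup Z_k$. By \eqref{e:thick2}, $\limsup_kP(X_k)<W$. The set $X_k$ contains an open neighborhood $O_k$ of $\supp V$. For fixed $k$ and $i\to\infty$,
\[
P(X_k\cup E_i)\leq P(X_k)+P(E_i;M\setminus O_k)\to P(X_k).
\]
For large $k$ and $i$, Lemma \ref{l:mono} gives $X_k\cup E_i\in\cO$. Applying \eqref{e:closed} first as $i\to\infty$ and then as $k\to\infty$ proves the claim.

Take $Z_k=\bigcup_{j\leq\ell}Y_k(\Sigma_j)$ and $D=\emptyset$. Since $\Omega\notin\cO$, the claim and \eqref{e:thick} show that equality holds in \eqref{e:mass}. In particular $\ell\geq1$. Set $\Sigma=\Sigma_1$, so that $2\cH^n(\Sigma)\leq W$.

We deduce the following. \emph{For every $c>0$ there is $\delta(c)>0$ such that there are no sets $D$ and $Z_k\to D$, with each $Z_k$ containing a neighborhood of $\Sigma$, that satisfy}
\begin{equation}\label{e:noD}
\Vol(D)<\delta(c),\qquad P(D)\leq2\cH^n(\Sigma)-c,\qquad\limsup_kP(Z_k)<2\cH^n(\Sigma).
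\end{equation}
Indeed, adding $Y_k(\Sigma_2),\dots,Y_k(\Sigma_\ell)$ to $Z_k$ and using the claim, we get $\Omega\cup D\in\cO$. On the other hand $P(\Omega\cup D)\leq W-c$, so $\Omega\cup D\in\cI$ by \eqref{e:near} if $\delta(c)$ is small.

\emph{Step 3: stability.} Suppose that $Q(\varphi)<0$. We may assume $\varphi\geq0$ and, by (F4), that $c:=\cH^n(\Sigma\setminus\supp\varphi)>0$. For small $\tau>0$ put $D=T(\tau\varphi)$ and $Z_k=B^k\cup T(\tau\varphi+\psi_k)$, with the $\psi_k$ small enough. Then
\[
P(D)\leq2\cH^n(\Sigma)-2c+O(\tau^2),\qquad\limsup_kP(Z_k)\leq2\cH^n(\Sigma)+\tau^2Q(\varphi)+o(\tau^2).
\]
So \eqref{e:noD} holds for small $\tau$, a contradiction.

\emph{Step 4: minimality near the singular set.} Suppose that $\Sigma=\partial G$, and put $c=\cH^n(\Sigma)$. Choose a neighborhood $U$ of $\sing\Sigma$ with $\Vol(U)<\delta(c)$ and $P(G;U)\leq c/2$. Suppose that $F\Delta G\Subset U$ and $P(F)<P(G)$. By \eqref{e:sub}, one of $F\cup G$ and $F\cap G$ has perimeter less than $P(G)$. After passing to complements if necessary, we may thus assume $F\supset G$.

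Put $D=F\setminus G$. Then $P(D)\leq P(F;U)+P(G;U)\leq c$. Write $Y_k=Y_k(\Sigma)$ and
\[
Z_k=D\cup Y_k=(F\cup Y_k)\setminus(G\setminus Y_k).
\]
By \eqref{e:sub},
\[
P(F\cup Y_k)\leq P(F)+P(G\cup Y_k)-P\big(F\cap(G\cup Y_k)\big).
\]
The last set converges to $G$. So \eqref{e:thick2} and lower semicontinuity give $\limsup_kP(F\cup Y_k)\leq P(F)$. Using \eqref{e:thick2} again, $\limsup_kP(Z_k)\leq P(F)+P(G)<2c$. Thus \eqref{e:noD} holds, a contradiction. Hence $G$ is minimizing in $U$.
\end{proof}

\subsection{Proof of Theorem \ref{t:structure}}
If (a) fails, take $\Omega$ from Lemma \ref{l:omega} and apply Proposition \ref{p:nocancel} or Proposition \ref{p:cancel}. \qed

\section{Proof of Theorems \ref{t:ricci}, \ref{t:general} and \ref{t:all}}\label{s:proofs}

\subsection{Perturbing a minimizer}
The next proposition localizes the generic regularity theorem for minimizers to a neighborhood of the singular set. The use of an ordered family follows \cite{CMS1,CMSW}. The comparison of two nearby leaves through a positive Jacobi field goes back to \cite{SimonMP}.

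\begin{proposition}[Approximation by minimizers with small singular set]\label{p:perturb}
Let $E$ be minimizing in $U$, and put $\Gamma=\partial E\cap U$. Assume that $S=\sing\Gamma$ is compact. Then there are a neighborhood $N\subset U$ of $S$ and minimizing boundaries $\Gamma_j$ in $N$, with small singular sets, such that $|\Gamma_j|\to|\Gamma|$ in $N$.
\end{proposition}

\begin{proof}
We may assume $S\neq\emptyset$. Choose open sets $S\subset N\Subset N'\Subset U'\Subset U$ such that $\overline{U'}$ contains no component of $\Gamma$. Let $h\geq0$ be a smooth function with $\{h>0\}=M\setminus\overline{N'}$. By (F2), every component of $\reg\Gamma\cap U'$ meets $\{h>0\}$.

\emph{Step 1: an ordered family.} For $t>0$ consider the functional
\[
J_t(F)=P(F)-t\int_Fh\qquad\text{on }[E\setminus U',E\cup U'].
\]
Its minimizers are closed under limits and, by \eqref{e:sub}, under unions. Let $E_t$ be the largest one, and put $\Gamma_t=\partial E_t\cap U'$. For $s<t$,
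\[
J_t(E_s\cup E_t)+J_s(E_s\cap E_t)\leq J_t(E_t)+J_s(E_s).
\]
So $E_s\cup E_t$ minimizes $J_t$, and hence $E_s\subset E_t$. Each $E_t$ is minimizing in $N'$.

Let $E_0=\lim_{t\to0}E_t$. It agrees with $E$ outside $U'$ and $P(E_0)\leq P(E)$, so it is minimizing in $U$. By (F2), $\partial E_0$ contains every component of $\Gamma$. Comparing areas gives $E_0=E$. By the regularity theory for almost minimizers of perimeter, $\Gamma_t\to\Gamma$ in $U'$ as varifolds and locally in Hausdorff distance, and smoothly away from $S$.

For small $t$, write $\Gamma_t$ over a given compact part of $\reg\Gamma\cap U'$ as the graph of a function $u_t$ in the outward direction. We claim that for every compact $K\subset\reg\Gamma\cap U'$ there are $c_K,t_K>0$ with
\begin{equation}\label{e:harnack}
u_t-u_s\geq c_K(t-s)\quad\text{on }K,\qquad0<s<t<t_K.
\end{equation}
It suffices to treat a compact subset of a connected domain $K'\Subset\reg\Gamma\cap U'$ that meets $\{h>0\}$. The graph of $u_t$ has mean curvature $th$. So $w=(u_t-u_s)/(t-s)\geq0$ solves a linear elliptic equation on $K'$ that converges, as $s,t\to0$, to
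\[
\Delta w+\big(|A|^2+\Ric(\nu,\nu)\big)w=-h.
\]
If \eqref{e:harnack} failed, the Harnack inequality would give a nonnegative solution of the limit equation with an interior zero. It would vanish identically by the strong maximum principle, which is impossible since $h\not\equiv0$ on $K'$.

\emph{Step 2: linear separation near the singular set.} We claim that there are $c,t_0>0$ such that
\begin{equation}\label{e:sep}
\dist(\Gamma_s\cap\overline N,\Gamma_t)\geq c\,(t-s),\qquad0<s<t<t_0.
\end{equation}
If not, there are $s_j<t_j\to0$ for which the distance $d_j$ on the left is $o(t_j-s_j)$. Let it be attained at $x_j\in\Gamma_{s_j}\cap\overline N$, and assume $x_j\to x\in\Gamma$. By \eqref{e:harnack}, $x\in S$.

First, $d_j>0$ for large $j$. Otherwise, by (F1), the component of $\Gamma_{s_j}\cap N$ through $x_j$ lies in $\Gamma_{t_j}$. By the monotonicity formula this component has area bounded below in a fixed ball around $x$. Since $\cH^n(S)=0$, it then contains points that converge to a point of $\reg\Gamma\cap N$. This contradicts \eqref{e:harnack}.

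Let $r_j\geq0$ be the regularity scale of $\Gamma_{s_j}$ at $x_j$. This is the supremum of the radii $r$ such that $\Gamma_{s_j}\cap B_r(x_j)$ is smooth with $|A|\leq1/r$. Since $x$ is singular, $r_j\to0$. Rescale by $\rho_j=\max\{r_j,d_j\}$ around $x_j$. Along a subsequence, $E_{s_j}$ and $E_{t_j}$ converge to minimizing sets $G\subset G'$ in $\RR^{n+1}$ with $0\in\partial G$, and $d_j/\rho_j\to d\in[0,1]$. The boundary $\partial G$ is not a hyperplane, because otherwise $r_j/\rho_j\to\infty$ by Allard's theorem. We now show that it is one.

Suppose that $d>0$. Then $\dist(\partial G,\partial G')=d$, and there is $v\in\partial G'$ with $|v|=d$. Hence $G+v\subset G'$, and the two boundaries meet at $v$. By (F1), $\partial G+v=\partial G'$. So for every regular point $z\in\partial G$, the segment from $z$ to $z+v$ realizes the distance between the two boundaries, and $v$ is normal to $\partial G$ at $z$. Thus $\partial G$ is a hyperplane.

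Suppose that $d=0$. Then $\rho_j=r_j$ for large $j$, so $0$ is a regular point of $\partial G$. By (F1), $G=G'$. Near the origin, the rescaled $\Gamma_{t_j}$ is the normal graph of a positive function over the rescaled $\Gamma_{s_j}$. By the choice of $x_j$, this function has its minimum at $x_j$. Divide it by that minimum. By the Harnack inequality we obtain in the limit a positive function $w$ near $0\in\partial G$ that has a minimum at $0$ and solves $\Delta w=-|A|^2w\leq0$. So $w$ is constant and $A=0$ near $0$. By (F1) and (F2), $\partial G$ is again a hyperplane. This proves \eqref{e:sep}.

\emph{Step 3: conclusion.} By \eqref{e:sep}, the hypersurfaces $\Gamma_t\cap N$, $0<t<t_0$, are pairwise disjoint, and $t$ is a Lipschitz function on their union. After decreasing $t_0$, their singular sets lie in a fixed compact subset of $N$. By Theorem \ref{t:cmsw}, almost all of them have small singular set. Choose a sequence of such $t$ tending to $0$.
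\end{proof}

\subsection{Surgery procedure}
The gluing below is that of \cite{Smale,CLS}, with a neighborhood of the singular set in place of a ball.

\begin{lemma}[Gluing]\label{l:glue}
Let $\Sigma$ be a minimal hypersurface of $(M,g)$, and let $N$ be an open set such that $S=N\cap\sing\Sigma$ is compact. Let $\Gamma_j$ be minimal hypersurfaces in $N$ with $|\Gamma_j|\to|\Sigma|$ in $N$. Then there are a neighborhood $N_0\Subset N$ of $S$, metrics $g_j\to g$, and $g_j$-minimal hypersurfaces $\Sigma_j$ with $|\Sigma_j|\to|\Sigma|$, such that for large $j$:
\begin{enumerate}
\item $(g_j,\Sigma_j)=(g,\Sigma)$ outside a compact subset of $N$;
\item $(g_j,\Sigma_j)=(g,\Gamma_j)$ in $N_0$;
\item $N\cap\sing\Sigma_j$ is a compact subset of $N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $S\subset N_0\Subset N_1\Subset N$ and $\chi\in C^\infty_c(N)$ with $\chi=1$ on $N_1$. By (F3), on compact subsets of $N\setminus S$ the hypersurface $\Gamma_j$ is the graph of a normal section $u_j$, and $u_j\to0$ smoothly. Let $\Sigma_j$ be $\Gamma_j$ near $S$ and the graph of $\chi u_j$ elsewhere. Its mean curvature vector $\vec H_j$ tends to zero smoothly. It is supported in a fixed compact subset of $N\setminus\overline{N_0}$, near which $\Sigma_j\to\Sigma$ smoothly.

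Let $\zeta$ be a fixed cutoff function, equal to $1$ near $0$ and with small support. For $x\in\supp\vec H_j$ and $v$ normal to $\Sigma_j$ at $x$, put
\[
f_j(\exp_xv)=\tfrac1n\,\zeta(|v|)\,\langle\vec H_j(x),v\rangle,
\]
and extend $f_j$ by zero. Then $f_j\to0$ smoothly, and $f_j$ has compact support in $N\setminus\overline{N_0}$. In the metric $g_j=e^{2f_j}g$, the mean curvature vector of $\Sigma_j$ is $e^{-2f_j}\big(\vec H_j-n(\nabla f_j)^\perp\big)=0$.
\end{proof}

Call a set $S\subset\sing\Sigma$ \emph{removable} if it is open and closed in $\sing\Sigma$ and has a neighborhood in which $\Sigma$ is a limit of local minimizers.

\begin{proposition}[Perturbing away a removable set]\label{p:surgery}
Let $\Sigma$ be a minimal hypersurface of $(M,g)$, let $S$ be removable, and let $N$ be an open set with $N\cap\sing\Sigma=S$. Then there are metrics $g_j\to g$ and $g_j$-minimal hypersurfaces $\Sigma_j$ with $|\Sigma_j|\to|\Sigma|$, such that $(g_j,\Sigma_j)=(g,\Sigma)$ outside a compact subset of $N$ and $N\cap\sing\Sigma_j$ is small.
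\end{proposition}

\begin{proof}
After shrinking $N$, there are local minimizers $F_i$ in $N$ with $|\partial F_i|\to|\Sigma|$ in $N$. Glue in their boundaries by Lemma \ref{l:glue}, and fix a large $i$. The singular set of the new hypersurface in $N$ is a compact subset of $N_0$ of zero volume. In a neighborhood of it, the metric is $g$, the hypersurface is $\partial F_i$, and $F_i$ is minimizing. Apply Proposition \ref{p:perturb} in this neighborhood, and then Lemma \ref{l:glue} once more. A diagonal sequence has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{t:all}}
Apply Theorem \ref{t:structure}. In case (a), let $\Sigma$ be the boundary of the local minimizer. It is a stable minimal hypersurface, and $\sing\Sigma$ is removable.

(1) If $\Sigma$ is stable, it is smooth by assumption and there is nothing to prove. Otherwise we are in case (c) with $\Sigma$ unstable. Then $\sing\Sigma$ is removable, and Proposition \ref{p:surgery} applies with $N=M$.

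(2) By Poincar\'e duality $H_n(M;\ZZ_2)=0$, so every minimal hypersurface of $M$ bounds a Caccioppoli set. Hence $\sing\Sigma$ is removable in cases (a) and (b), and we conclude as before.

In case (c), put $S=\sing\Sigma$, and let $S_0$ be the set of points of $S$ that lie in no removable set. It is compact, and it is a union of components of $S$. Two distinct components of the compact set $S$ can be separated by a partition of $S$ into two compact sets. By (c), one of these two sets is removable. So $S_0$ is empty or a single component of $S$.

An open and closed subset of a removable set is removable. We can therefore write $S\setminus S_0$ as a finite or countable disjoint union of nonempty removable sets $S_1,S_2,\dots$. Each compact subset of $S\setminus S_0$ meets only finitely many of them. Let $N_k$ be the open neighborhood of $S_k$ of radius
\[
\min\{1/k,\ \tfrac13\dist(S_k,S\setminus S_k)\}.
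\]
The sets $N_k$ are pairwise disjoint, miss $S_0$, and form a locally finite family in $M\setminus S_0$.

Fix $m\in\mathbb N$. Apply Proposition \ref{p:surgery} in $N_1,N_2,\dots$ successively. At step $k$, change the metric by less than $2^{-k-m}$ in $C^{k+m}$, and the area by less than $2^{-k}$. Let $(g^k,\Sigma^k)$ be the result of $k$ steps. Then $g^k$ converges smoothly to a metric $\tilde g$, and $\tilde g\to g$ as $m\to\infty$. The varifolds $|\Sigma^k|$ converge to $|\tilde\Sigma|$, where
\[
\tilde\Sigma=\Big(\Sigma\setminus\bigcup_kN_k\Big)\cup\bigcup_k\big(\Sigma^k\cap N_k\big).
\]
Hence $|\tilde\Sigma|$ is stationary for $\tilde g$. By local finiteness, $\tilde\Sigma$ is closed and $\sing\tilde\Sigma\setminus S_0$ is small. So $\tilde\Sigma$ is a minimal hypersurface for $\tilde g$.

Finally, let $x\in S_0$. Each $\Sigma^k$ agrees with $\Sigma$ near $x$, and the density of $\Sigma$ at $x$ exceeds $1$ by Allard's theorem. By upper semicontinuity the density of $\tilde\Sigma$ at $x$ also exceeds $1$. Thus $S_0\subset\sing\tilde\Sigma$, and $\sing\tilde\Sigma$ is the union of $S_0$ and a small set. \qed

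\subsection{Proof of Theorems \ref{t:ricci} and \ref{t:general}}
Small sets are empty when $\dim M\leq11$, so Theorem \ref{t:general} is part (2) of Theorem \ref{t:all}.

For Theorem \ref{t:ricci}, let $\cG$ be the set of $g\in\Met_{\Ric>0}(M)$ that admit a smooth closed embedded \emph{nondegenerate} minimal hypersurface whose area differs from $W(g)$ by less than $\eps$. The width is continuous in $g$, and nondegenerate minimal hypersurfaces persist under small changes of the metric by the implicit function theorem \cite{White}. So $\cG$ is open.

To prove density, let $g\in\Met_{\Ric>0}(M)$. By (F4) there is no stable minimal hypersurface. So Theorem \ref{t:structure} gives a minimal hypersurface of area $W(g)$ whose singular set is removable. Proposition \ref{p:surgery} gives metrics $g_j\to g$ and smooth $g_j$-minimal hypersurfaces $\Sigma_j$ whose areas tend to $W(g)$. As in \cite{IMN}, replace $g_j$ by $e^{2\tau f}g_j$, where $f$ is smooth and equals $\dist(\cdot,\Sigma_j)^2$ near $\Sigma_j$. The hypersurface $\Sigma_j$ stays minimal with the same area, and the spectrum of its Jacobi operator is shifted by $2n\tau$. So it is nondegenerate for all small $\tau>0$. Hence $g\in\overline\cG$. \qed

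\end{document}
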